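# Gaussian fluctuations of the current in the totally asymmetric exclusion process with site disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the totally asymmetric simple exclusion process (TASEP) on $\mathbb Z$ with bounded i.i.d. jump rates attached to the sites. For flat initial conditions of any density outside the plateau of the flux, we find the scaling limit of the current through a bond. Its fluctuations have order $t^{1/2+o(1)}$, compared with $t^{1/3}$ without disorder, and are asymptotically determined by the environment. The limit is Brownian motion if the flux is differentiable at the given density, and a moving minimum of Brownian motion otherwise. For the step initial condition we prove an invariance principle along almost every ray on which the flux is not maximal. The main step is to show that a tilted passage time across $n$ sites is additive up to an error $o(\sqrt n)$.

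## 1 Introduction

The fluctuations of the homogeneous TASEP are known in great detail. After Rost [21] had found the hydrodynamic profile for the step initial condition, Johansson [18] showed that the current has fluctuations of order $t^{1/3}$ with a Tracy–Widom limit. Flat initial conditions of any density give the same exponent and a different Tracy–Widom law [16]. These results rest on exact formulas.

When the jump rate of each site is random, no such formulas are available, and the invariant measures are not explicit. This model was studied by Tripathy and Barma [27] and Krug [19]. Seppäläinen [22] proved its hydrodynamic limit; see [4] for more general attractive systems. The flux has a plateau around density $1/2$, as shown by Bahadoran and Bodineau [3] and Sly [24]; see also [2]. All these results are laws of large numbers. We know of no previous result giving the exponent or the limit law of the fluctuations.

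More is known for other kinds of inhomogeneity. If the rates are attached to the particles, product invariant measures survive [23]. Gravner, Tracy and Widom [17] found Gaussian fluctuations produced by the environment in an exactly solvable growth model, and this is the closest precedent for the phenomenon described here. A single slow bond was treated in [5], and a regime of vanishing asymmetry and disorder in [15].

In this paper we determine the exponent and the limit law off the plateau, for every non-degenerate bounded law of the site disorder. Our approach comes from the work of Černý and Drewitz [9] on branching random walk in a random environment. They introduce a tilt under which the logarithm of the quantity of interest becomes additive in space, and recover that quantity as a random Legendre transform. In their setting additivity follows from the strong Markov property. For TASEP exact additivity fails, and most of our work goes into proving a substitute.

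## 2 Definition of the model and main results

The environment is a family $\xi=(\xi(x))_{x\in\mathbb Z}$ with law $\mathbb P$. We assume throughout that

$$\text{the }\xi(x)\text{ are i.i.d.},\qquad 0<\xi_-:=\operatorname{ess\,inf}\xi(0)<\operatorname{ess\,sup}\xi(0)=1. \tag{ENV}$$

The value $1$ only fixes the unit of time. A particle at $x$ jumps to $x+1$ at rate $1/\xi(x)$ if that site is empty. We write $P^\xi$ for the quenched law and $\mathbf P$ for the averaged law. The *current* $N(t,x)$ is the number of jumps from $x$ to $x+1$ up to time $t$.

We use the standard last-passage representation. Give the vertex $(x,j)\in\mathbb Z^2$, in column $x$ and row $j$, the weight $\xi(x)\omega(x,j)$, where the $\omega(x,j)$ are independent standard exponentials. Paths take steps $(1,0)$ and $(-1,1)$. The *height* of a path is its number of steps of the second kind. Its *weight* is the sum of the weights of all its vertices but the last. Let $T(u,u')$ be the largest weight of a path from $u$ to $u'$, with $\max\emptyset=-\infty$.

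Label the particles from right to left, so that particle $0$ is the rightmost one in $(-\infty,0]$, and let $x_j$ be their initial positions. Particle $k$ leaves a site $x\ge x_k$ at time

$$G(x,k)=\xi(x)\omega(x,k)+\max_jT\big((x_j,j),(x,k)\big). \tag{2.1}$$

By [22], see also [3], the limit

$$g(y)=\lim_{n\to\infty}n^{-1}T\big((0,0),(n,\lfloor yn\rfloor)\big),\qquad y>0, \tag{2.2}$$

exists almost surely and is deterministic and concave. The hydrodynamic flux is the concave function given by

$$f(\rho)=f(1-\rho)=\inf_{y>0}\frac{y+\rho}{g(y)},\qquad 0<\rho\le\tfrac12. \tag{2.3}$$

Its maximum is $1/4$, and the *plateau* is the interval $\{f=1/4\}$.

### 2.1 Behavior of the current

Our first result concerns a deterministic flat initial condition of density $\rho\in(0,1)$,

$$\sup_{j\in\mathbb Z}|x_j+j/\rho|<\infty, \tag{INI}$$

with $\rho$ off the plateau,

$$f(\rho)<1/4. \tag{SUB}$$

Let $\mathcal C=\{|c|:f'(\rho+)\le c\le f'(\rho-)\}$ be the set of characteristic speeds. The deterministic normalization $\sigma_n(\mu)$ is defined in (2.6) below and satisfies $\sigma_n(\mu)=n^{1/2+o(1)}$.

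**Theorem 2.1.** *Assume (ENV), (INI) and (SUB), and let $\mu=1/f(\rho)$. Under $\mathbf P$, the finite-dimensional distributions of*

$$t\mapsto\frac{N(nt,0)-f(\rho)nt}{f(\rho)\,\sigma_n(\mu)}$$

*converge as $n\to\infty$ to those of $t\mapsto\min_{c\in\mathcal C}B(ct)$, where $B$ is a standard Brownian motion. If $f$ is differentiable at $\rho$, the limit is thus a Brownian motion with variance $|f'(\rho)|$.*

By concavity, $f$ is differentiable at all but countably many densities.

For the step initial condition, in which exactly the sites $x\le0$ are occupied, we obtain a functional limit theorem. The flux on the ray of speed $1/g(y)$ is $1/g'(y)$, so (SUB) now reads $g'(y)>4$.

**Theorem 2.2.** *Assume (ENV) and start from the step initial condition. For Lebesgue-almost every $y>0$ with $\mu:=g'(y)>4$, and with $v=1/g(y)$, the processes*

$$[0,\infty)\ni t\mapsto\frac{\mu\,\big(N(nt,\lfloor vnt\rfloor)-yvnt\big)}{\sqrt v\,\sigma_n(\mu)}$$

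*converge in $\mathbf P$-distribution, in the Skorokhod topology, to standard Brownian motion.*

*Remark 2.3.* In both theorems the current agrees, up to $o(\sigma_n)$, with a function of $\xi$ alone; see (6.3) and (6.6). We show that $\sigma_n^2/n$ is slowly varying and lies between a positive constant and $(\ln n)^{1+o(1)}$. We do not prove that it converges.

### 2.2 The tilted passage time

Both theorems will be deduced from two results on an auxiliary quantity. A *crossing* of $[a,b)$ is a path from column $a$ to column $b$ whose vertices, except the last, lie in the columns $a,\dots,b-1$. Let $T_{a,b}(j,j')$ be the largest weight of a crossing from $(a,j)$ to $(b,j')$. For $\mu>4$ set

$$m_{a,b}(k)=E^\xi\big[T_{a,b}(0,k)\big],\qquad \Phi_{a,b}(\mu)=\sup_{k\ge0}\big(m_{a,b}(k)-\mu k\big), \tag{2.4}$$

and $\Phi_{a,a}=0$. The variable $\Phi_{a,b}$ depends only on $(\xi(x))_{a\le x<b}$, and by (4.1) below it lies in $[0,2(b-a)]$. Crossings can be concatenated, and $P^\xi$ is invariant under shifts of the rows. Hence

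$$D_{a,b,c}:=\Phi_{a,c}-\Phi_{a,b}-\Phi_{b,c}\ge0,\qquad a\le b\le c. \tag{2.5}$$

We may therefore define

$$\Lambda(\mu)=\lim_{n\to\infty}\frac{\mathbb E[\Phi_{0,n}(\mu)]}n,\qquad Z_{a,b}=\Phi_{a,b}-(b-a)\Lambda,\qquad \sigma_n^2(\mu)=\operatorname{Var}\Phi_{0,n}(\mu). \tag{2.6}$$

**Theorem 2.4.** *Let $p\ge1$ and $\delta>0$. Locally uniformly in $\mu>4$, for $a<b<c$ and $n=c-a$,*

$$\|D_{a,b,c}\|_p\le C\sqrt n\,(\ln n)^{-1/2+\delta}.$$

**Theorem 2.5.** *Let $\mu>4$ and $\delta>0$. The sequence $\sigma_n^2/n$ is slowly varying, and for $n\ge2$,*

$$\operatorname{Var}\xi(0)\le\sigma_n^2/n\le C(\ln n)^{1+\delta}.$$

*Each of the processes $t\mapsto Z_{0,\lfloor nt\rfloor}/\sigma_n$ and $t\mapsto Z_{-\lfloor nt\rfloor,0}/\sigma_n$ converges in $\mathbb P$-distribution to standard Brownian motion.*

## 3 Strategy of the proof

In [9] the tilt is conjugate to the time a random walk needs to reach a given site. Our tilt $\mu$ is conjugate to the particle label, and the condition $\mu>4$ corresponds to the condition in [9] that the velocity be supercritical. As in [9], we prove an invariance principle at fixed tilt, show that the randomness of the optimal tilt can be neglected, and invert.

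Section 4 shows that $m_{a,b}$ is concave, so that it can be recovered exactly from $\Phi_{a,b}$. It also gives the bound $D_{a,b,c}\le C\sqrt{n\ln n}$, which is too large to yield a central limit theorem.

Section 5 improves this bound in two steps. First, the quenched fluctuations of a single passage time are of order at most $\sqrt{n/\ln n}$. Here we use the averaging idea of Benjamini, Kalai and Schramm [7], extended to continuous weights in [6]. Only vertical shifts are available for the averaging, so we must also show that geodesics rarely linger in one column.

Second, we reduce a maximum over all endpoints to a maximum over polylogarithmically many, by rerouting a short final piece of the path. This follows an idea of Alexander and Zygouras [1] for homogeneous directed polymers. Theorem 2.5 then results from repeated halving, as in [20] and [10].

Section 6 returns to the current. The Appendix contains the concentration inequalities we use and a lemma on convex functions.

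**Notational conventions.** Fix a compact interval $\Delta\subset(4,\infty)$ that contains the tilt of interest in its interior. Put

$$\kappa=(\min\Delta-4)/4,\qquad \Delta'=\Delta+[-\kappa,\kappa],\qquad C_0=2/\kappa.$$

The *tilted weight* of a path of height $k$ is its weight minus $\mu k$. A *loop* is a path that ends in the column where it starts. The parameter $n$ is large, $M\ge1$ is an arbitrary fixed constant, and

$$\varepsilon_n=\sqrt{n/\ln n},\qquad L=(\ln n)^5,\qquad K=\lceil(\ln n)^{40}\rceil,\qquad r=\lfloor n/K\rfloor.$$

Note that $\sqrt r\,L=o(\varepsilon_n)$. Constants $c,C$ may depend on fixed parameters, but not on $n$, on the realization $\xi$, or on the tilt in $\Delta'$.

We write $X\prec\varepsilon_n$ if $\|X\|_{L^p(\mathbf P)}\le C_{p,\delta}(\ln n)^\delta\varepsilon_n$ for all $p\ge1$ and $\delta>0$. Taking $p$ large shows that this property passes to the maximum of $(\ln n)^{O(1)}$ variables that satisfy it uniformly.An event is *negligible* if its probability is $O(n^{-A})$ for every $A$. All our variables have $L^p$ norms bounded by a power of $n$, so negligible events can be ignored in moment estimates.

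## 4 Basic properties of tilted passage times

A path of height $k$ from column $a$ to column $b$ has $S=b-a+2k$ steps. Let $T$ denote the passage time between its endpoints, either unrestricted or restricted to crossings. Comparison with $\xi\equiv1$, superadditivity and Rost's shape theorem [21] give

$$E^\xi T\le\big(\sqrt{b-a+k}+\sqrt k\big)^2\le2S. \tag{4.1}$$

If $\mu\in\Delta'$, $b\ge a$ and $k\ge C_0(b-a)$, then $2S-\mu k\le-2\kappa k$. In particular, all maximizers in (2.4) are at most $C_0(b-a)$. Moreover, Lemma A.1 gives, for every $\xi$,

$$P^\xi\big(|T-E^\xi T|\ge t\big)\le2\exp\{-c\min(t^2/S,t)\}. \tag{4.2}$$

### 4.1 Concavity

Define the *deficit* of the height $k$ by

$$d_{a,b}(k)=\Phi_{a,b}(\mu)-m_{a,b}(k)+\mu k\ge0.$$

We omit the indices $a,b$ when no confusion can arise.

**Lemma 4.1.** *Let $\xi\in[\xi_-,1]^{\mathbb Z}$ and $n=b-a\ge2$.*

*(a) $T_{a,b}(j,j')$ is non-increasing in $j$ and non-decreasing in $j'$, and $m_{a,b}$ is concave.*

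*(b) There is $c_0>0$ such that, for large $n$ and $\mu\in\Delta'$, the bound $d(k)\le c_0n$ implies $c_0n\le k\le C_0n$.*

*Proof.* (a) Monotonicity follows by inserting two steps in the first two or the last two columns.

For concavity, take crossings $\pi$ from $(a,0)$ to $(b,k+1)$ and $\pi'$ from $(a,1)$ to $(b,k)$. Parametrize both by $x+2j$, which increases by one at each step. The difference of their columns is even and changes by at most two per step. At parameter $a+2$ the path $\pi'$ is weakly to the left of $\pi$, and at parameter $b+2k$ it is to the right. Hence the paths meet. Exchanging them at a common vertex gives

$$T_{a,b}(0,k+1)+T_{a,b}(1,k)\le T_{a,b}(0,k)+T_{a,b}(1,k+1).$$

Taking expectations proves concavity.

(b) The upper bound follows from the observation after (4.1). For the lower bound, consider the two crossings of height one that change row at column $a+1$ and at column $b-1$. They show that

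$$m(1)-m(0)\ge E^\xi\Big(\sum_{x=a+2}^{b-1}\xi(x)\big(\omega(x,0)-\omega(x,1)\big)\Big)^+.$$

The right-hand side tends to infinity with $b-a$, uniformly in $\xi$. Thus $\Phi\ge m(0)+1$ on all intervals of some fixed length $R_0$. Since $m(0)$ is additive, (2.5) gives $\Phi_{a,b}\ge m_{a,b}(0)+\lfloor n/R_0\rfloor$.

On the other hand, there are at most $\binom{n+2k}{k}$ crossings of height $k$, each of mean weight at most $m(0)+2k$. Bernstein's inequality and a union bound show that $m(k)\le m(0)+n/(3R_0)$ for $k\le c_0n$, if $c_0$ is small. Such $k$ have deficit larger than $c_0n$. ∎

By part (a) and (4.1), for $k\ge c(b-a)$,

$$0\le m(k+1)-m(k)\le m(k)/k\le C. \tag{4.3}$$

This allows us to read the deficit off from tilts close to $\mu$. For $\mu\in\Delta$ and real $k$, put

$$\tilde d(k)=\sup_{|\nu-\mu|\le\kappa}\big(\Phi(\mu)-\Phi(\nu)+(\mu-\nu)k\big).$$

This function of $k$ is convex and $\kappa$-Lipschitz.

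**Lemma 4.2.** *For every $c>0$ there is $C$ such that $\tilde d(k)\le d(k)\le C\tilde d(k)$ for all integers $k\ge c(b-a)$, provided $b-a\ge2$.*

*Proof.* The first inequality holds because $\Phi(\nu)\ge m(k)-\nu k$. For the second, let $\nu^*=m(k+1)-m(k)$. Extending (2.4) to all real tilts, concavity gives $\Phi(\nu^*)=m(k)-\nu^*k$. The expression under the supremum is concave in $\nu$, vanishes at $\mu$, and equals $d(k)$ at $\nu^*$. At $\mu+\theta(\nu^*-\mu)$, with $\theta\in[0,1]$, it is therefore at least $\theta d(k)$. By (4.3), this point lies within $\kappa$ of $\mu$ for a constant $\theta>0$. ∎

### 4.2 A priori estimates

**Lemma 4.3.** *Outside an event that is $P^\xi$-negligible uniformly in $\xi$, the following holds for all $\mu\in\Delta'$.*

*(a) Every passage time with endpoints in $[-n^2,n^2]^2$ satisfies $|T-E^\xi T|\le\sqrt S(\ln n)^2$.*

*(b) A path in this box from column $a$ to column $b\ge a$, of height $k\ge C_0(b-a)$, has tilted weight at most $L-\kappa k$. This applies in particular to loops.*

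*(c) Every path in this box from column $a$ to column $b\ge a$ has tilted weight at most $\Phi_{a,b}+\sqrt{b-a+1}\,L$.*

*Proof.* Part (a) follows from (4.2) and a union bound. In the situation of (b), it bounds the tilted weight by

$$-2\kappa k+C\sqrt k(\ln n)^2\le-\kappa k+C(\ln n)^4.$$

For (c), cut the path at its first visit to column $b$ and at the last preceding visit to column $a$. This produces two loops and a crossing. The last display applies to the loops, and to the crossing if its height is at least $C_0(b-a)$. Otherwise apply (a) to the crossing. ∎

**Lemma 4.4.** *Outside a $\mathbb P$-negligible event,*

$$|Z_{a,b}(\mu)|\le\sqrt{b-a}\,L\qquad\text{for all }-n^2\le a\le b\le n^2,\ \mu\in\Delta'. \tag{4.4}$$

*Furthermore,*

$$\Lambda(\mu)=\max_{y>0}\big(g(y)-\mu y\big). \tag{4.5}$$

*Proof.* Let $\ell=c-a$, and let $k\le C_0\ell$ be a maximizer for $\Phi_{a,c}$. Cutting a crossing at its first and last visits to column $b$ gives

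$$T_{a,c}(0,k)\le\max_{0\le j\le j'\le k}\Big(T_{a,b}(0,j)+T\big((b,j),(b,j')\big)+T_{b,c}(j',k)\Big). \tag{4.6}$$

By (4.1), each of the $O(\ell^2)$ sums has mean at most $\Phi_{a,b}+\Phi_{b,c}+\mu k$. Hence (4.2) gives $D_{a,b,c}\le C\sqrt{\ell\ln\ell}$ for every $\xi$. In particular,

$$0\le\ell\Lambda-\mathbb E[\Phi_{0,\ell}]=\sum_{i\ge1}2^{-i}\,\mathbb E\big[D_{0,2^{i-1}\ell,2^i\ell}\big]\le C\sqrt{\ell\ln(2\ell)}. \tag{4.7}$$

Now halve an interval of length $\ell\le2n^2$ repeatedly, down to length one. This writes $\Phi$ as $\sum_x\xi(x)$ plus $O(\ln n)$ generations of terms $D$. Within a generation these terms are independent, and the squares of their deterministic bounds sum to at most $C\ell\ln n$. Hoeffding's inequality gives $|\Phi-\mathbb E\Phi|\le C\sqrt\ell(\ln n)^3$ outside a negligible event. Since $Z$ is $C\ell$-Lipschitz in $\mu$, a union bound over intervals and over a net of tilts proves (4.4).

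Lemma 4.3(c) and (4.4) imply $g(y)-\mu y\le\Lambda(\mu)$ for all $y$. Conversely, the maximizers for $\Phi_{0,n}$ lie in $[c_0n,C_0n]$, and the convergence (2.2) is uniform on $[c_0,C_0]$ by monotonicity. Since crossings are paths, Lemma 4.3(a) gives $\Lambda(\mu)\le\max_{c_0\le y\le C_0}(g(y)-\mu y)$. ∎

We denote by $\mathcal G_n$ the event that (4.4) and the conclusions of Lemma 4.3 hold.

## 5 Almost additivity

In this section $\mu\in\Delta$.

### 5.1 Quenched fluctuations

**Lemma 5.1.** *For every $p\ge1$, every $\xi$, and every $k$ with $d_{0,n}(k)\le n^{2/3}$,*

$$E^\xi\big|T_{0,n}(0,k)-m_{0,n}(k)\big|^p\le C_p\,\varepsilon_n^p.$$

*Proof.* All expectations and norms in this proof are quenched. By Lemma 4.1(b), $k$ is of order $n$.

*Step 1: averaging.* Put $h=\lfloor n^{1/4}\rfloor$, $T_i=T_{0,n}(i,k+i)$ and $\bar T=h^{-1}\sum_{0\le i<h}T_i$. Each $T_i$ has mean $m(k)$ and is at most $T_{0,n}(0,k+h)$. By (4.3), $\|T_0-\bar T\|_1\le Ch$. By (4.2), $\|T_0-\bar T\|_{2p}\le C\sqrt n$. Interpolation gives $\|T_0-\bar T\|_p\le Cn^{1/2-c}$, so it suffices to treat $\bar T$.

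*Step 2: most vertices have small influence.* Let $\gamma_i$ be the almost surely unique optimal path for $T_i$, without its last vertex. For a vertex $u$, set

$$q_u=h^{-1}\#\{0\le i<h:u\in\gamma_i\},\qquad p_u=E^\xi q_u.$$

Then $\sum_up_u=n+2k$. We claim that

$$\sum_up_u^2\le Cn^{19/20}. \tag{5.1}$$

Let $\ell_x$ be the number of visits of $\gamma_0$ to column $x$. By shift invariance, $p_u$ is also the mean of $h^{-1}\#\{0\le i<h:u-(0,i)\in\gamma_0\}$. In column $x$, these variables are bounded by $\min(1,\ell_x/h)$ and sum to $\ell_x$. Jensen's inequality gives

$$\sum_up_u^2\le E^\xi\sum_x\ell_x\min(1,\ell_x/h). \tag{5.2}$$

Divide $[0,n)$ into intervals with lengths between $R=\lfloor n^{1/8}\rfloor$ and $2R$, and cut $\gamma_0$ at its first visits to their endpoints. Call a piece *long* if its height is at least $C_0$ times the length of its interval. Let $k^*$ be the total height of the long pieces. On the event of Lemma 4.3, summing (b) and (c) over the pieces and using (2.5) gives

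$$\Phi_{0,n}-n^{2/3}-\sqrt nL\le T_0-\mu k\le\Phi_{0,n}+CnL/\sqrt R-\kappa k^*.$$

The long pieces therefore contain at most $CnL/\sqrt R$ vertices in total.

Every other piece has at most $CR$ steps, so it stays within $CR$ of its interval. Together, these pieces visit a given column at most $CR$ times. If $\ell_x>2CR$, at least half of the visits to $x$ thus belong to long pieces. The right-hand side of (5.2) is consequently at most $CnR/h+CnL/\sqrt R$, which proves (5.1).

By the Cauchy–Schwarz inequality, it follows that $\sum_up_u^{3/2}\le Cn^{39/40}$.

*Step 3: moments.* Write $\omega(u)=(\zeta_{u,1}^2+\zeta_{u,2}^2)/2$ with independent standard Gaussians, and let $X=(\bar T-m(k))/\sqrt n$. By (4.2), all moments of $X$ are bounded. We have

$$|\partial_{u,e}X|\le|\zeta_{u,e}|\,q_u/\sqrt n,\qquad |\nabla X|^2\le\frac{2\bar T}{\xi_-n}\le C\big(1+|X|/\sqrt n\big).$$

For an integer $s\ge1$, these bounds and Hölder's inequality yield

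$$\sum_{u,e}\|\partial_{u,e}(X^s)\|_2^2\le CE^\xi X^{2s-2}+Cn^{-1/2},\qquad \|\partial_{u,e}(X^s)\|_1\le Cn^{-1/2}p_u^{3/4}.$$

Lemma A.2 with $\theta=n^{1/160}$ now gives

$$\operatorname{Var}^\xi(X^s)\le\frac{C}{\ln n}E^\xi X^{2s-2}+Cn^{-1/80}.$$

We have $E^\xi X=0$ and $(E^\xi X^s)^2\le E^\xi X^2\,E^\xi X^{2s-2}$. Induction on $s$ shows that $E^\xi X^{2s}\le C_s(\ln n)^{-s}$, as required. ∎

### 5.2 Freeing one endpoint

Define

$$F_{a,b}(j)=\max_{0\le k\le C_0(b-a)}\big(T_{a,b}(j,j+k)-\mu k\big),$$

and define $F^*_{a,b}(j)$ in the same way with $T_{a,b}(j-k,j)$. Both are non-negative.

**Lemma 5.2.** *We have $(F_{0,n}(0)-\Phi_{0,n})^+\prec\varepsilon_n$ and $(F^*_{0,n}(0)-\Phi_{0,n})^+\prec\varepsilon_n$.*

*Proof.* We work on $\mathcal G_n$ and write $F=F_{0,n}(0)$. By Lemma 4.1, the set

$$J=\{k:d_{0,n}(k)\le\sqrt nL\}$$

is an integer interval $[k_-,k_+]\subset[c_0n,C_0n]$. It depends only on $\xi$. Lemma 4.3(a,b) shows that, for $0\le k\le n^2$,

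$$T_{0,n}(0,k)-\mu k\ge F-\sqrt n\quad\Longrightarrow\quad k\in J. \tag{5.3}$$

Let $J'$ be the integer interval $[\lfloor k_-r/n\rfloor,\lceil k_+r/n\rceil]$, and let $w=|J'|$. We first show that all heights in $J'$ are nearly optimal for $[n-r,n)$. Applying (4.4) to both intervals gives, for every real $z$,

$$\tilde d_{n-r,n}(zr)\le\frac rn\,\tilde d_{0,n}(zn)+4\sqrt rL.$$

If $zn\in[k_-,k_+]$, then $\tilde d_{0,n}(zn)\le\sqrt nL$ by convexity. Lemma 4.2 and the Lipschitz property of $\tilde d$ thus imply

$$d_{n-r,n}(k')\le C\sqrt rL,\qquad k'\in J'. \tag{5.4}$$

Take a path attaining $F$, and let $j$ be the row of its first visit to column $n-r$. By Lemma 4.3(c), the rest of the path has tilted weight at most $\Phi_{n-r,n}+2\sqrt rL$. Choose $k'\in J'$ with $j+k'\in w\mathbb Z$, and replace the rest of the path by the optimal crossing from $(n-r,j)$ to $(n,j+k')$.

By (5.4) and Lemma 4.3(a), this lowers the tilted weight by at most $C\sqrt rL$. By (5.3), the new final row belongs to $J$. Therefore

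$$F\le\Phi_{0,n}+C\sqrt rL+\max_{k\in J\cap w\mathbb Z}\big(T_{0,n}(0,k)-m_{0,n}(k)\big).$$

The set $J\cap w\mathbb Z$ depends only on $\xi$ and has at most $n/r+1\le3K$ elements. Lemma 5.1 now gives the claim for $F$.

For $F^*$, use the interval $[0,r)$ and replace the part of the path before its last visit to column $r$. ∎

### 5.3 Proofs of Theorems 2.4 and 2.5

*Proof of Theorem 2.4.* We may take $a=0$. On the event of Lemma 4.3, part (b) of that lemma and (4.6) give

$$T_{a,c}(0,k)-\mu k\le F_{a,b}(0)+F^*_{b,c}(k)+3L,$$

where $k$ is a maximizer for $\Phi_{a,c}$. Take quenched expectations. Then apply Jensen's inequality and Lemma 5.2 at the scales $b-a$ and $c-b$. ∎

Let $\bar\Phi_i=\Phi_{(i-1)r,ir}-\mathbb E[\Phi_{0,r}]$ for $i\ge1$. These variables are i.i.d. By (4.4) and (4.7), they satisfy $|\bar\Phi_i|\le2\sqrt rL$ on $\mathcal G_n$ whenever $ir\le n^2$.

**Proposition 5.3.** *Uniformly in $\mu\in\Delta$,*

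$$\max_{0\le x\le Mn}\Big|Z_{0,x}-\sum_{1\le i\le x/r}\bar\Phi_i\Big|\prec\varepsilon_n.$$

*Consequently,*

$$\max\big\{|Z_{0,x}-Z_{0,x'}|:0\le x,x'\le Mn,\ |x-x'|\le2r\big\}\prec\varepsilon_n. \tag{5.5}$$

*The corresponding statements hold for $Z_{-x,0}$.*

*Proof.* First let $x$ be a multiple of $r$. Inserting Theorem 2.4 into the series (4.7) gives $\mathbb E[Z_{0,x}]\prec\varepsilon_n$.

Halve $[0,x)$ repeatedly, cutting at multiples of $r$, until all intervals have length $r$. Then $Z_{0,x}-\mathbb E[Z_{0,x}]-\sum_i\bar\Phi_i$ is a sum of $O(\ln K)$ generations of centered terms $D-\mathbb ED$. Terms of one generation are independent. They belong to disjoint intervals of length at least $r$, and $\ln r\sim\ln n$. By the Marcinkiewicz–Zygmund inequality and Theorem 2.4, each generation contributes $\prec\varepsilon_n$.

There are $O(K)$ multiples of $r$ to consider, so we may take the maximum over them. For $ir\le x\le(i+1)r$, (2.5) and (4.4) give, on $\mathcal G_n$,

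$$Z_{0,ir}-\sqrt rL\le Z_{0,x}\le Z_{0,(i+1)r}+\sqrt rL.$$

This covers the remaining $x$. The proof for $Z_{-x,0}$ is identical. ∎

*Proof of Theorem 2.5.* We begin with the lower bound on $\sigma_n$. Let $\gamma$ be the optimal path for $T_{0,n}(0,k)$. The event $\{u\in\gamma\}$ is increasing in $\omega(u)$, so

$$E^\xi[\omega(u);u\in\gamma]\ge P^\xi(u\in\gamma).$$

The path visits every column $x\in[0,n)$. Evaluating it in the modified environment shows that increasing $\xi(x)$ by $\delta$ increases $m_{0,n}(k)$ by at least $\delta$. The same is then true of $\Phi_{0,n}$. Hence

$$\sigma_n^2\ge\sum_{x=0}^{n-1}\operatorname{Var}\big(\mathbb E[\Phi_{0,n}\mid\xi(x)]\big)\ge n\operatorname{Var}\xi(0).$$

For the upper bound, halve $[0,n)$ down to length one. By Theorem 2.4, the generation with lengths of order $2^i$ has standard deviation at most $C\sqrt n\,i^{-1/2+\delta/2}$. Summing over $i\le C\ln n$ gives the bound.

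Proposition 5.3 and the lower bound show that $\sigma_{\lfloor nt\rfloor}^2\sim tK\sigma_r^2$ for each $t>0$. This proves slow variation. Finally,

$$\frac{K\,\mathbb E[\bar\Phi_1^4]}{(K\sigma_r^2)^2}\le\frac{CL^4}K\to0.$$

The functional central limit theorem for triangular arrays therefore applies to $(\bar\Phi_i)$, and Proposition 5.3 transfers it to $Z$. ∎

### 5.4 Paths that are not crossings

**Lemma 5.4.** *We have*

$$\max_{0\le x\le Mn}\ \max_{0\le k\le n^{3/2}}\Big(T\big((0,0),(x,k)\big)-\mu k-\Phi_{0,x}\Big)^+\prec\varepsilon_n.$$

*The same holds for $T((-x,-k),(0,0))$, with $\Phi_{-x,0}$ in place of $\Phi_{0,x}$.*

*Proof.* Work on $\mathcal G_n$. First let $x$ be a positive multiple of $r$, and allow $k\le2n^{3/2}$. Decompose the path into a loop of some height $j$, a crossing of $[0,x)$, and another loop. By Lemma 4.3(b), its tilted weight is at most

$$F_{0,x}(j)-\kappa j+3L.$$

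By Lemma 4.3(c), this is below $\Phi_{0,x}$ unless $j\le C\sqrt nL$.

Round $j$ down to a multiple $j'$ of $\lfloor\sqrt r\rfloor$. Lemmas 4.1(a) and 4.3(b) give $F_{0,x}(j)\le F_{0,x}(j')+\mu\sqrt r+L$. Only $(\ln n)^{O(1)}$ pairs $(x,j')$ remain, so Lemma 5.2 applies.

For other $x$, let $x'$ be the next multiple of $r$. Append to the path a crossing of $[x,x')$ with tilted weight at least $(x'-x)\Lambda-2\sqrt rL$, which exists on $\mathcal G_n$. Then use the first case and (5.5).

The second statement follows in the same way from the bound on $F^*$. ∎

## 6 Fluctuations of the current

### 6.1 Passage times in a fixed direction

Let $-y$ be a subgradient of $\Lambda$ at $\mu>4$, and put

$$H(\nu)=\Lambda(\nu)-\Lambda(\mu)+(\nu-\mu)y\ge0.$$

We call $(y,\mu)$ *regular* if, for all $\nu\ne\mu$ sufficiently close to $\mu$ and with $\lambda=\ln(1/|\nu-\mu|)$,

$$H(\nu)\ge c(\nu-\mu)^2,\qquad H\big(\mu\pm\lambda^6(\nu-\mu)\big)\le\lambda^{17}H(\nu). \tag{6.1}$$

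By convexity, the first bound then holds for all $|\nu-\mu|\le\kappa$, with a smaller $c$. Lemma A.3 supplies the regular pairs we need.

**Proposition 6.1.** *If $(y,\mu)$ is regular and $k=yn+O(1)$, then*

$$T_{0,n}(0,k)-\mu k-\Phi_{0,n}(\mu)\prec\varepsilon_n.$$

*Proof.* Write $Z=Z_{0,n}$ and

$$U(\nu)=\Phi_{0,n}(\mu)-\Phi_{0,n}(\nu)+(\mu-\nu)yn=Z(\mu)-Z(\nu)-nH(\nu).$$

This function is concave and vanishes at $\mu$. By Lemma 4.2,

$$d(k)\le C+C\sup_{|\nu-\mu|\le\kappa}U(\nu).$$

In particular, $d(k)\le C\sqrt nL$ on $\mathcal G_n$. Lemma 5.1 therefore applies, and it remains to show that $d(k)\prec\varepsilon_n$.

We first claim that, uniformly over deterministic $\nu$ with $1/n\le|\nu-\mu|\le\kappa$ and $H(\nu)\le n^{-1/2}$,

$$Z(\nu)-Z(\mu)\prec\varepsilon_n. \tag{6.2}$$

For such $\nu$, the first bound in (6.1) shows that $\lambda$ is of order $\ln n$. The function

$$V(\nu')=Z_{0,r}(\nu')-Z_{0,r}(\mu)+rH(\nu')$$

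is convex and vanishes at $\mu$. On $\mathcal G_n$, its values at $\mu\pm\lambda^6(\nu-\mu)$ are at most

$$2\sqrt rL+r\lambda^{17}n^{-1/2}\le3\sqrt rL.$$

Convexity gives $|V(\nu)|\le3\lambda^{-6}\sqrt rL\le C\sqrt r/\ln n$. Thus the independent centered variables $\bar\Phi_i(\nu)-\bar\Phi_i(\mu)$ have $L^p$ norms at most $C\sqrt r/\ln n$. The sum of $K$ of them has norm at most $C\sqrt n/\ln n$, and Proposition 5.3 proves (6.2).

Fix $\delta\in(0,1/2)$ and let $\eta=(\ln n)^\delta\varepsilon_n$. Choose $\nu_1>\mu$ with $nH(\nu_1)=\eta$, and let $\nu_0=(\mu+\nu_1)/2$. Since $H$ is Lipschitz, (6.2) applies to both points. So, for any $A$, we have $|Z(\nu_i)-Z(\mu)|\le\eta$ for $i=0,1$, except on an event of probability $O((\ln n)^{-A})$.

Outside that event, $-2\eta\le U(\nu_1)\le0$ and $U(\nu_0)\le\eta$. By concavity, $U\le0$ to the right of $\nu_1$. For $\nu\in[\mu,\nu_1]$,

$$U(\nu)\le2U(\nu_0)-U(2\nu_0-\nu)\le4\eta.$$

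The same argument applies to the left of $\mu$. Using $d(k)\le C\sqrt nL$ on the exceptional event and taking $A$ large, we obtain $\|d(k)\|_p\le C\eta$. ∎

### 6.2 Proof of Theorem 2.1 (flat initial condition)

Exchanging particles with holes and reflecting space, we may assume $\rho<1/2$. For real $t$ write $\sigma_t=\sigma_{\lfloor t\rfloor}(\mu)$. We will prove that

$$N(t,0)=f(\rho)\Big(t-\max_{c\in\mathcal C}Z_{-\lfloor ct\rfloor,0}\Big)+o_{\mathbf P}(\sigma_t). \tag{6.3}$$

The theorem then follows from Theorem 2.5 and the symmetry of Brownian motion.

Since $g(y)\le4y+2$ and $\mu>4$, the infimum in (2.3) is approached along bounded $y$. Together with (4.5), this gives $\Lambda(\mu)=\rho\mu$. The same holds at nearby densities, so the local inverse of $f$ is $\phi\mapsto\phi\Lambda(1/\phi)$. Set $y_-=-\Lambda'(\mu+)$ and $y_+=-\Lambda'(\mu-)$. Differentiating the inverse from both sides gives

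$$\mathcal C=\Big\{\frac1{\mu(\rho+y)}:y_-\le y\le y_+\Big\}.$$

Let $A_k=\mu k\,\mathcal C$. We claim that

$$G(0,k)=\mu k+\max_{a\in A_k}Z_{-\lfloor a\rfloor,0}+o_{\mathbf P}(\sigma_k). \tag{6.4}$$

We use the preceding results with $n=k$. Put $Y_j=T((x_j,j),(0,k))-\mu k$ and $a_j=-x_j$. By (2.1), $G(0,k)=\mu k+\max_jY_j+O_{\mathbf P}(1)$, and only indices $-Ck\le j\le k$ contribute. By (INI), $a_j\Lambda(\mu)=\mu j+O(1)$.

*Localization.* For $j<0$, the paths defining $Y_j$ have at most $2k+C$ steps, because $\rho<1/2$. By (4.1), $Y_j\le-ck$ on $\mathcal G_k$.

For $j\ge0$ and $\nu\in\Delta'$, Lemma 4.3(c) and (4.4) give, on $\mathcal G_k$,

$$Y_j\le(\nu-\mu)(k-\rho a_j)+a_j\big(\Lambda(\nu)-\Lambda(\mu)\big)+C\sqrt kL.$$

Fix $\delta>0$. If $a_j\ge\max A_k+\delta k$, take $\nu$ slightly larger than $\mu$. If $a_j\le\min A_k-\delta k$, take $\nu$ slightly smaller. In either case $Y_j\le-c(\delta)k$.

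*Upper bound.* By Lemma 5.4, shifted by $k$ rows,

$$\max_{0\le j\le k}\big(Y_j-Z_{x_j,0}\big)^+\prec\varepsilon_k.$$

Localization and the asymptotic equicontinuity given by Theorem 2.5 yield the upper bound in (6.4).

*Lower bound if $y_-<y_+$.* For $y\in(y_-,y_+)$, the pair $(y,\mu)$ is regular by Lemma A.3. Take $j=\lfloor\rho k/(\rho+y)\rfloor$, so that $k-j=ya_j+O(1)$. Proposition 6.1 gives $Y_j\ge Z_{x_j,0}-o_{\mathbf P}(\sigma_k)$. Apply this on a fine finite net of values $y$, and use equicontinuity again.

*Lower bound if $y_-=y_+$.* Let $\hat k(j)$ be the smallest maximizer in (2.4) for the interval $[x_j,0)$. Let $j\ge0$ be the first index with $\hat k(j)+j\ge k$. This index depends only on $\xi$, is of order $k$, and satisfies

$$\hat k(j-1)\le k-j\le\hat k(j).$$

The deficit is convex and vanishes at $\hat k(j)$, and $m_{x_j,0}\ge m_{x_{j-1},0}$. Hence, using (5.5),

$$d_{x_j,0}(k-j)\le d_{x_j,0}\big(\hat k(j-1)\big)\le\Phi_{x_j,0}-\Phi_{x_{j-1},0}\prec\varepsilon_k.$$

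Lemma 5.1, applied conditionally on $\xi$, gives $Y_j\ge Z_{x_j,0}-o_{\mathbf P}(\sigma_k)$. Localization then forces $a_j$ to lie within $o_{\mathbf P}(k)$ of the single point of $A_k$. This completes the proof of (6.4).

It remains to invert. Let $X_t$ be the maximum in (6.3). For fixed $z\in\mathbb R$ and $k=\lfloor f(\rho)(t+z\sigma_t)\rfloor$, (6.4) and Theorem 2.5 give

$$G(0,k)=t+z\sigma_t+X_t+o_{\mathbf P}(\sigma_t).$$

We have $N(t,0)\le k$ if and only if $G(0,k)>t$. Since $X_t/\sigma_t$ is tight, letting $z$ range over a fine finite grid proves (6.3). ∎

### 6.3 Proof of Theorem 2.2 (step initial condition)

By Lemma A.3, we may assume that $(y,\mu)$ is regular. By (4.5), $\Lambda(\mu)=g(y)-\mu y$. The maximum in (2.1) is now attained at $j=0$.

Consider an interval of large length $\ell\le2r$ and a height $k=y\ell+e$ with $|e|\le y\ell/2$. On $\mathcal G_n$, Lemma 4.2 and the first bound in (6.1) give

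$$d(k)\le C\sqrt rL+C\sup_{w\in\mathbb R}\big(|we|-c\ell w^2\big)\le C\big(\sqrt rL+e^2/\ell\big). \tag{6.5}$$

Let $r\le x\le Mn$ and $|k-yx|\le n^{2/3}$. Choose a multiple $x'\ge0$ of $r$ with $r\le x-x'\le2r$. Concatenate optimal crossings from $(0,0)$ to $(x',\lfloor yx'\rfloor)$ and from there to $(x,k)$.

Proposition 6.1 controls the first crossing, simultaneously for the $O(K)$ values of $x'$. The second has tilted weight at least $(x-x')\Lambda-C\sqrt rL$, by (6.5). With (5.5), this gives a lower bound for $G(x,k)$, and Lemma 5.4 gives the matching upper bound. Thus there is $\mathcal E\prec\varepsilon_n$ such that, for all these $(x,k)$,

$$\big|G(x,k)-xg(y)-\mu(k-yx)-Z_{0,x}\big|\le\mathcal E.$$

If $x=\lfloor vt\rfloor$, then $t=xg(y)+O(1)$. Since $N(t,x)\le k$ if and only if $G(x,k)>t$, we obtain, with probability tending to one and for all $t$ with $r\le x\le Mn$,

$$\big|N(t,x)-yx+Z_{0,x}/\mu\big|\le C\big(\mathcal E+\sqrt rL\big). \tag{6.6}$$

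This estimate extends to $0\le x<r$, where $|Z_{0,x}|\le\sqrt rL$ on $\mathcal G_n$. The lower bound on $N$ follows from Lemma 4.3(c). For the upper bound, (6.5) gives $G(x,\lfloor yx\rfloor)\ge t-C\sqrt rL$, which is trivial if $x$ is bounded. Moreover,

$$G(x,k+1)\ge G(x,k)+\xi_-\omega(x,k+1).$$

Outside a negligible event, a further $C\sqrt rL$ rows therefore bring $G$ above $t$.

The right-hand side of (6.6) is $o_{\mathbf P}(\sigma_n)$, and $M$ is arbitrary. Theorem 2.5 completes the proof. ∎

## 7 Open questions

1. Does $\sigma_n^2/n$ converge to a finite limit? It would suffice to replace the exponent $-1/2+\delta$ in Theorem 2.4 by any number below $-1$.
2. What are the fluctuations on the plateau? Our argument does not apply there, because loops no longer have a cost proportional to their height.
3. Off the plateau, are the quenched fluctuations of order $t^{1/3}$, with Tracy–Widom limits?
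4. Does Theorem 2.1 hold in the Skorokhod topology, and does Theorem 2.2 hold on every ray with non-maximal flux?

## Appendix A: Auxiliary results

### A.1 Concentration inequalities

**Lemma A.1** ([25], [8]). *Let $F$ be a Lipschitz function of finitely many independent standard exponentials, with $\sum_i(\partial_iF)^2\le S$ and $\max_i|\partial_iF|\le1$ almost everywhere. Then, with a universal $c>0$,*

$$P(|F-EF|\ge t)\le2e^{-c\min(t^2/S,t)},\qquad t\ge0.$$

**Lemma A.2** ([26], [14]). *Let $F\in W^{1,2}$ be a function of finitely many independent standard Gaussians. With a universal $C$, for every $\theta>1$,*

$$\operatorname{Var}F\le C\sum_i\frac{\|\partial_iF\|_2^2}{1+\ln(\|\partial_iF\|_2/\|\partial_iF\|_1)}\le C\sum_i\Big(\frac{\|\partial_iF\|_2^2}{\ln\theta}+\theta^2\|\partial_iF\|_1^2\Big).$$

The first inequality is the Gaussian form of Talagrand's inequality; see also [11]. The second follows by distinguishing whether the ratio of the two norms exceeds $\theta$. The classical inequalities and limit theorems for independent sums used in the text can be found in [12] and [13].

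### A.2 Regular directions

**Lemma A.3.** *(a) If $-y$ is an interior point of the subdifferential of $\Lambda$ at $\mu>4$, then $(y,\mu)$ is regular.*

*(b) For almost every $y>0$ with $g'(y)>4$, the pair $(y,g'(y))$ is regular.*

*Proof.* (a) Near $\mu$, the function $H(\nu)$ lies between two positive multiples of $|\nu-\mu|$. This implies (6.1).

(b) At almost every $y$, the concave function $g$ has a second-order Taylor expansion. With $\mu=g'(y)$, (4.5) gives

$$H(\nu)=\max_{z>0}\big(g(z)-g(y)-\nu(z-y)\big).$$

Taking $z-y$ to be a small multiple of $\mu-\nu$ proves the first bound in (6.1).

For the second bound, we may restrict attention to $y$ with $g'(y)$ in the interior of $\Delta$. Let $Y(\nu)=-\Lambda'(\nu+)$. This function is non-increasing and bounded on $\Delta'$, and

$$H(\nu)=\int_\mu^\nu\big(y-Y(\nu')\big)\,d\nu'.$$

For a large integer $l$, put $w=2^{-l}$ and $Q=l^7$. For $iw\in\Delta$, put

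$$O_i=Y\big((i-2Q)w\big)-Y\big((i+2Q)w\big).$$

Then $\sum_iO_i\le CQ$, so the set

$$\bigcup_i\big\{y:|y-Y(iw)|<l^{-9}O_i\big\}$$

has Lebesgue measure at most $Cl^{-2}$. By the Borel–Cantelli lemma, almost every $y$ lies outside it for all large $l$.

Fix such a $y$. For $\nu$ close to $\mu$, choose $l$ with $2w\le|\nu-\mu|<4w$. Choose $iw$ on the same side of $\mu$ as $\nu$, with $0<|iw-\mu|\le w$. Monotonicity of $Y$ gives

$$H(\nu)\ge w\,|y-Y(iw)|\ge wl^{-9}O_i,\qquad H(\mu\pm Qw)\le QwO_i\le l^{16}H(\nu).$$

For large $l$ we have $\lambda^6|\nu-\mu|\le Qw$ and $l^{16}\le\lambda^{17}$. This proves the second bound. ∎
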